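\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{introremark}{Remark}
\newenvironment{introthm}[1]{\par\medskip\noindent\textbf{Theorem \ref{#1}.}\itshape}{\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}{\mathrm{in}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The two-point problem for the planar Euler equation]{Every area-preserving deformation of a bounded part of the plane is produced by an Euler flow}
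\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the two-point problem of ideal hydrodynamics for bounded portions of a planar fluid. Given any smooth area-preserving diffeomorphism $\varphi$ of $\R^2$ and any compact set $Q$, there is a classical solution of the unforced Euler equation, with finite energy and compactly supported vorticity, whose time-one flow map is equal to $\varphi$ on $Q$. In particular, the hydrodynamical exponential map of the plane has dense image in the compact-open topology. We also show that every area-preserving isotopy is approximated on compact sets, uniformly in time, by flows of smooth solutions.

The proof follows Zentner's method of approximating area-preserving isotopies by shears and realising the shears geometrically, one after another. Our shears are the displacements left behind by vortex pairs that pass at a distance. A weak additional vorticity, found by a fixed point argument, removes the error of the approximation.
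\end{abstract}

\maketitle

\section*{Introduction}

In Arnold's description \cite{Arnold}, a motion of an ideal incompressible fluid is a geodesic in the group of volume-preserving diffeomorphisms. The exponential map of this geometry sends an initial velocity to the positions of the particles at time one. The \emph{two-point problem} asks for its image: which rearrangements of its particles can a fluid carry out when it is left to itself?

Ebin and Marsden \cite{EM} proved that on a compact manifold every volume-preserving diffeomorphism close to the identity occurs. For distant targets one would like to minimise the action. However, Shnirelman \cite{Sh85,Sh94} showed that minimisers need not exist, and in Brenier's relaxation of the problem \cite{Brenier} particles are allowed to split. In dimension two the exponential map has Fredholm properties \cite{Sh05,EMP}, and whether it is onto is a long-standing question, see \cite{MP,KMS}. We are not aware of any two-dimensional domain for which its image was known to be dense.

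We answer the question for bounded portions of a fluid that fills the plane. Throughout, area-preserving maps also preserve the orientation.

\begin{introthm}{main}
Let $\varphi$ be a smooth area-preserving diffeomorphism of $\R^2$, let $Q\subset\R^2$ be compact, and let $n\geq1$. There is a compactly supported vorticity $\omega_0$ of class $C^n$ and of integral zero such that the flow $\Phi_t$ of the corresponding solution of the Euler equation satisfies $\Phi_1=\varphi$ on $Q$.
\end{introthm}

No smallness is assumed of $\varphi$, and the conclusion is an exact equality. If an approximation suffices, one can prescribe the whole path, and the solution is $C^\infty$.

\begin{introthm}{isotopy}
Let $(\psi^t)_{t\in[0,1]}$ be a smooth isotopy of $\R^2$ through area-preserving diffeomorphisms, with $\psi^0=\id$. Let $Q$ be compact, $k\geq2$ and $\eps>0$. There is a smooth compactly supported vorticity of integral zero, vanishing near $Q$, whose flow is $\eps$-close to $\psi^t$ in $C^k(Q)$ for all $t\in[0,1]$.
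\end{introthm}

Thus, in the compact-open $C^\infty$-topology, geodesics are dense among all smooth paths that start at the identity.

\begin{introremark}
For general $\varphi$ the compact set cannot be dispensed with, because the displacement $\Phi_1-\id$ of such a solution tends to zero at infinity. Our proof needs the room available in the plane. It does not settle the two-point problem in a compact container, nor does it decide whether a compactly supported $\varphi$ can be matched on all of $\R^2$. The regularity $n$ in Theorem \ref{main} is arbitrary but finite.
\end{introremark}

\begin{introremark}
The closest earlier results that we know belong to control theory. Building on Coron's work \cite{Coron}, Glass and Horsin \cite{GH} steer a material curve approximately to a given position by acting on the boundary of the domain. Nersesyan \cite{Nersesyan} approximately prescribes the flow map of a viscous fluid by means of an external force. Here nothing acts on the fluid after the initial time, and we use the freedom in the initial datum instead.
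\end{introremark}

\subsection*{Geometric realisation of isotopies by vortex pairs}
Our method comes from Zentner's work on $SU(2)$-representations of $3$-manifold groups \cite[Sections 2--4]{Zentner}. There, a holonomy perturbation in a thickened torus acts on a space of flat connections as a shear, and perturbations in consecutive layers act as the composition of their shears. Since the Fourier terms of a divergence-free vector field generate shears, such compositions approximate every area-preserving isotopy. This approximation was extended to the $C^k$-topology in \cite{SZ}. It has its roots in Anders\'en--Lempert theory \cite{AL}, and a related theorem is due to Turaev \cite{Turaev}.

In a fluid, we replace the holonomy perturbation by a pair of opposite vortices. The pair travels along a straight line. After it has passed, each particle has been displaced parallel to that line, by an amount that depends only on its distance from the line. This is the drift studied by Maxwell \cite{Maxwell} and Darwin \cite{Darwin}, and it is precisely a shear. The consecutive layers become consecutive times of arrival. These can be built into the initial datum, by placing the pairs at suitable distances.

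\subsection*{Strategy of the proof of Theorem \ref{main}}
We prescribe the state of the fluid at an intermediate time $0$. It consists of distant vortex pairs, together with a weak velocity field $v/T$ supported in a disc around $Q$, where $T$ is large.

During an interval $[0,T_0]$ with $T_0\ll T$, the pairs pass the disc one after another and approximately produce $\varphi$. The weak field has no time to act. During the long interval $[-T,0]$ the pairs are far away, and the weak field produces a small displacement close to $v$. The size of the displacements available in this way does not depend on the number of pairs. So we may first make the error of the approximation small enough, and then choose $v$ to cancel it. The general plan of approximating by shears and then correcting exactly also appears, for a different purpose, in the work of Berger and Turaev \cite{BT}.

\subsection*{Outline of the paper}
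Section \ref{s:euler} collects standard facts. Section \ref{s:pair} computes the shear produced by one pair, and Section \ref{s:approx} approximates isotopies by such shears. Section \ref{s:nested} controls the interaction between the pairs. Section \ref{s:blobs} replaces point vortices by smooth vorticity, and Section \ref{s:BS} contains the estimate needed for the weak field. These are combined in Section \ref{s:technical}. Theorem \ref{main} is proved in Section \ref{s:main}, and Section \ref{s:appl} gives two applications.

\section{The Euler equation in the plane}\label{s:euler}

We write $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The open disc of radius $R$ about the origin is $B_R$. We fix $\alpha\in(0,1)$. The norms of $C^m(\R^2)$ and $C^{k,\alpha}(\R^2)$, which include the supremum norm, are $\norm{\cdot}_m$ and $\norm{\cdot}_{k,\alpha}$. Norms on a compact set $D$ are written $\norm{\cdot}_{m;D}$ and $\norm{\cdot}_{k,\alpha;D}$. An \emph{isotopy} is a smooth family $(\psi^t)_{t\in[0,1]}$ of area-preserving diffeomorphisms of $\R^2$ with $\psi^0=\id$.

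The Euler equation for the vorticity $\omega=\curl u$ is
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
Its flow $\Phi_t$ is defined by $\partial_t\Phi_t=u(t,\Phi_t)$ and $\Phi_0=\id$. We use the following classical facts, see \cite[Chapters 4 and 8]{MB}.

\begin{theorem}\label{classical}
Let $k\geq2$, and let $\omega_0\in C^{k-1,\alpha}$ have compact support. Then \eqref{euler} has a solution for all $t\in\R$, with $\omega(t)=\omega_0\circ\Phi_t^{-1}$ and with $\norm{u(t)}_{k,\alpha}$ locally bounded in $t$. It is unique among the weak solutions with bounded, compactly supported vorticity. It is smooth if $\omega_0$ is, and it has finite energy if $\int\omega_0=0$.
\end{theorem}

If initial vorticities with supports in a common disc converge uniformly, then their flows converge locally uniformly. Indeed, the velocities are uniformly bounded and log-Lipschitz, so the flows subconverge, and uniqueness identifies the limit. If $\omega(t)$ is a solution and $\lambda>0$, then $\lambda\omega(\lambda t)$ is a solution with flow $\Phi_{\lambda t}$.

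The next lemma is Gronwall's inequality, applied to the flow equation and its derivatives.

\begin{lemma}\label{gronwall}
Let $m\geq1$. Let $X,Y$ be time-dependent vector fields on a possibly infinite time interval, with $\int(\norm{X}_{m+1}+\norm{Y}_{m+1})\,dt\leq A$. Then their flows between any two times satisfy
\[
\norm{\Phi^X-\id}_{m+1}\leq C,\qquad \norm{\Phi^X-\Phi^Y}_m\leq C\int\norm{X-Y}_m\,dt,
\]
where $C$ depends only on $m$ and $A$.
\end{lemma}

If $\norm{\eta-\id}_{k,\alpha}\leq A$ and $\norm{\eta'-\id}_{k,\alpha}\leq A$, the chain rule gives, for $j\leq k$,
\begin{equation}\label{composition}
\norm{f\circ\eta}_{j,\alpha}\leq C\norm{f}_{j,\alpha},\qquad
\norm{f\circ\eta-f\circ\eta'}_{k,\alpha}\leq C\norm{f}_{k+2}\norm{\eta-\eta'}_{k,\alpha},
\end{equation}
with $C=C(k,\alpha,A)$.

Given $R>2$, we fix a smooth function $\chi$ supported in $B_{R+1}$ and equal to $1$ near $\overline B_R$. A divergence-free field $b$ on $\overline B_{R+1}$ can be written as $b=\nabla^\perp H$ with $H(0)=0$, and we put
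\[
\tilde b=\nabla^\perp(\chi H).
\]
This field is divergence-free on $\R^2$ and equals $b$ on $\overline B_R$. It satisfies $\norm{\tilde b}_m\leq C\norm{b}_{m;\overline B_{R+1}}$.

\section{The passage of a vortex pair is a shear}\label{s:pair}

Point vortices $z_\nu$ with circulations $\Gamma_\nu$ move according to
\[
\dot z_\nu=\sum_{\nu'\neq\nu}\Gamma_{\nu'}K(z_\nu-z_{\nu'}).
\]
Two vortices with circulations $\pm4\pi a$ at the points $q\pm d$ therefore both have velocity $-4\pi aK(2d)$. If $d=ae^\perp$ for a unit vector $e$, this velocity is $e$. The field that they generate is $4\pi aV(x;q,d)$, where
\[
V(x;q,d)=K(x-q-d)-K(x-q+d).
\]
For $|d|\leq1$ and $|x-q|\geq|d|+\frac14$, the field $V$ and each of its derivatives in $x,q,d$ are $O(|x-q|^{-2})$. The field $V$ and its derivatives in $x$ are also $O(|d|\,|x-q|^{-2})$.

\begin{definition}
Fix $R>2$. An oriented line $\ell$ is \emph{remote} if its distance from the origin exceeds $R+2$. Let $e$ be its direction and $p$ its point nearest to the origin. A \emph{passage} is a remote line together with a number $a\in(0,\frac12]$. Its field is
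\[
w(t,x)=4\pi a\,V(x;\,p+te,\,ae^\perp).
\]
For $t\in[-\infty,\infty]$ we denote by $F^t$ the flow of $\tilde w$ from time $-\infty$ to time $t$.
\end{definition}

We have $\norm{\tilde w(t)}_m\leq C_ma^2(1+t^2)^{-1}$. So $F^t$ is well defined, and Lemma \ref{gronwall} gives
\begin{equation}\label{excursion}
\norm{F^t-\id}_m\leq C_ma^2\qquad\text{for all }t.
\end{equation}
The same lemma shows that $F^t$ depends continuously on $\ell$ in every $C^m$, uniformly in $t$.

\begin{prop}\label{shear}
Fix a remote line $\ell$. For small $a$, the restriction of $F^\infty$ to $\overline B_{R-1}$ is a shear $x\mapsto x+f_a(\dist(x,\ell))\,e$. As $a\to0$ we have, in every $C^m(\overline B_{R-1})$,
\[
F^\infty=\id+a^4Y_\ell+O(a^6),\qquad\text{where}\quad Y_\ell(x)=\frac{8\pi}{\dist(x,\ell)^3}\,e.
\]
\end{prop}

\begin{proof}
By \eqref{excursion}, for small $a$ the trajectories in question stay in $B_R$, where $\tilde w=w$. Choose a complex coordinate $z$ in which $p=0$ and $e=1$, and put $s=a^2$. The trajectories lie in $\{|\operatorname{Im}z|>2\}$ and solve
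\begin{equation}\label{particle}
\frac{d\bar z}{dt}=\frac{4s}{(z-t)^2+s}.
\end{equation}
In the frame of the pair the motion is steady, and the stream function
\[
2a\log\frac{|z-t-ia|}{|z-t+ia|}+\operatorname{Im}z
\]
is conserved. Hence $\operatorname{Im}z$ has the same limit at $t=\pm\infty$. If $z(t)$ is a solution, so is $z(t-c)+c$ for real $c$. Therefore the total displacement is parallel to $\ell$ and depends only on $\operatorname{Im}z$.

The substitution $t=\tan\theta$ turns \eqref{particle} into
\[
\frac{d\bar z}{d\theta}=\frac{4s}{(z\cos\theta-\sin\theta)^2+s\cos^2\theta},\qquad -\frac\pi2\leq\theta\leq\frac\pi2 .
\]
The denominator does not vanish for $|\operatorname{Im}z|>1$ and $0\leq s\leq\frac14$. So the solution is a smooth function of $\theta$, of $s\geq0$ and of the initial point $z_0$. We may thus expand $z=z_0+sz_1+s^2z_2+O(s^3)$, with all derivatives in $z_0$. From \eqref{particle} we find
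\[
\bar z_1=\frac4{z_0-t},\qquad \frac{d\bar z_2}{dt}=-\frac{32}{(\bar z_0-t)(z_0-t)^3}-\frac4{(z_0-t)^4}.
\]
In particular $z_1(\infty)=0$. The last term integrates to zero over $\R$. With $y=\operatorname{Im}z_0$, the residue theorem gives
\[
\bar z_2(\infty)=-32\int_{\R}\frac{dt}{(t+iy)(t-iy)^3}=\frac{8\pi}{|y|^3}.\qedhere
\]
\end{proof}

\section{Approximation of isotopies by passages}\label{s:approx}

This section adapts \cite[Section 3]{Zentner}. The difference is that only the special shears of Proposition \ref{shear} are available.

\begin{lemma}\label{fourier}
Every smooth divergence-free vector field on $\R^2$ is a limit in $C^m(\overline B_R)$ of finite sums $\sum c_iY_{\ell_i}$, with $c_i>0$ and $\ell_i$ remote.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the closure of the set of these sums. Reversing the orientation of $\ell$ changes the sign of $Y_\ell$, so $\mathcal V$ is a linear subspace.

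Fix a unit vector $e$ and put $y=x\cdot e^\perp$. The lines $\{y=c\}$ with $c>R+2$ show that $(c-y)^{-3}e\in\mathcal V$. Differentiating in $c$, we obtain $(c-y)^{-j}e\in\mathcal V$ for all $j\geq3$. For fixed $c$, the function $(c-y)^{-1}$ is a nowhere vanishing coordinate on $[-R,R]$. By the Weierstrass theorem, its powers of exponent at least $3$ span a dense subspace of $C^m([-R,R])$. So $\mathcal V$ contains every smooth shear field $f(x\cdot e^\perp)e$.

Now let $X=\nabla^\perp H$. Cut off $H$ outside a neighbourhood of $\overline B_R$, and extend it periodically with a large period. The Fourier series of this extension converges in $C^{m+1}$, and $\nabla^\perp$ of each of its terms is a shear field.
\end{proof}

Given a list of $N$ passages, we write $F_j^t$ for their flows, and we put $\Psi_0=\id$ and $\Psi_j=F_j^\infty\circ\Psi_{j-1}$.

\begin{theorem}\label{schedule}
Let $(\psi^t)$ be an isotopy and $D$ a closed disc, with $\psi^t(D)\subset B_{R-2}$ for all $t$. Let $m\geq1$ and $0<\delta<1$. There is a list of $N$ passages, along pairwise non-parallel lines, such that
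\[
\norm{F_j^\tau\circ\Psi_{j-1}-\psi^t}_{m;D}<\delta
\]
whenever $1\leq j\leq N$, $\tau\in[-\infty,\infty]$ and $|t-\frac j{N+1}|\leq\frac1{N+1}$.
\end{theorem}

\begin{proof}
Let $X_t$ be the vector field that generates $\psi^t$. By Lemma \ref{fourier} and a partition of unity in $t$, we can approximate it in $C^{m+1}(\overline B_R)$, uniformly in $t$, by
\[
X_t'=\sum_{i=1}^lc_i(t)Y_{\ell_i},
\]
with smooth positive functions $c_i$. Apply Lemma \ref{gronwall} to the cut-off fields. For a sufficiently good approximation, the flow $\hat\psi^t$ of $X'_t$ is $\delta/3$-close to $\psi^t$ in $C^m(D)$.

Let $h=1/M$ for a large integer $M$. For $\mu=0,\dots,M-1$, the $\mu$-th \emph{round} consists of $l$ passages along $\ell_1,\dots,\ell_l$, with $a^4=hc_i(\mu h)$ in the $i$-th of them. By Proposition \ref{shear}, the round acts on any fixed compact subset of $B_{R-1}$ as
\[
\id+hX'_{\mu h}+O(h^{3/2}),
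\]
in $C^m$ and uniformly in $\mu$. The flow of $X'$ from time $\mu h$ to time $(\mu+1)h$ has the same expansion. Hence the two induced maps on $m$-jets differ by $O(h^{3/2})$ on bounded sets, and the second has Lipschitz constant $1+O(h)$ there. By the discrete Gronwall inequality, the composition of the first $\mu$ rounds is within $O(h^{1/2})$ of $\hat\psi^{\mu h}$ in $C^m(D)$. The same induction shows that the images of $D$ stay in a compact subset of $B_{R-1}$.

By \eqref{excursion}, an incomplete round changes this by a further $O(h^{1/2})$. If the $j$-th of the $N=lM$ passages belongs to round $\mu$, then $j/(N+1)=\mu h+O(h)$. So for large $M$ the required inequalities hold with $2\delta/3$ in place of $\delta$. Finally, with $N$ fixed, we rotate the $N$ lines slightly to make them pairwise non-parallel.
\end{proof}

\section{Nested passages}\label{s:nested}

We fix $k\geq2$ and a list of $N$ passages along pairwise non-parallel lines, with data $p_j,e_j,a_j$ and fields $w_j$. The letters $c,C$ denote positive constants that may depend on these choices and on $R$, but not on the parameter $S$, which is assumed to be large. We put
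\begin{equation}\label{scales}
T_0=(N+1)S,\qquad T=S^4,\qquad \sigma=T^{-2}.
\end{equation}
The $j$-th pair is meant to be centred at
\[
q_j^*(t)=p_j+(t-jS)e_j ,
\]
so that it passes the origin at time $jS$. For $i\neq j$ the vectors $e_i,e_j$ are linearly independent, and therefore
\begin{equation}\label{separation}
|q_i^*(t)-q_j^*(t)|\geq c\,(|t-iS|+|t-jS|)-C\geq c'(S+|t|).
\end{equation}

The index $\nu$ runs over the $2N$ symbols $(j,\pm)$, and $\Gamma_{j,\pm}=\pm4\pi a_j$. Let $I\subset[-T,T_0]$ be an interval containing $0$. We consider curves $z_{j,\pm}=q_j\pm d_j$ on $I$, with $q_j(0)=q_j^*(0)$ and $d_j(0)=a_je_j^\perp$, which satisfy
\begin{equation}\label{A}\tag{A}
|d_j-a_je_j^\perp|\leq S^{-3/2},\qquad |q_j-q_j^*|\leq S^{-3/2}(S+|t|).
\end{equation}
Under this condition the $2N$ points stay at mutual distance at least $c$. Different pairs stay at distance at least $c(S+|t|)$, and
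\begin{equation}\label{distance}
\dist(z_{j,\pm}(t),B_{R+1})\geq c\,(1+|t-jS|).
\end{equation}

\begin{prop}\label{ode}
Suppose that \eqref{A} holds on $I$, and that
\[
\dot z_\nu=\sum_{\nu'\neq\nu}\Gamma_{\nu'}K(z_\nu-z_{\nu'})+f_\nu,\qquad \int_I|f_\nu|\,dt\leq S^{-2}.
\]
Then \eqref{A} holds with $CS^{-2}$ in place of $S^{-3/2}$.
\end{prop}

\begin{proof}
Near the $j$-th pair, the field of the other pairs is $O((S+|t|)^{-2})$, and its gradient is $O((S+|t|)^{-3})$. The two vortices of the $j$-th pair induce the same velocity on each other. With $f=\sum_\nu|f_\nu|$ we therefore have
\[
|\dot d_j|\leq C(S+|t|)^{-3}+f .
\]
Hence $|d_j-a_je_j^\perp|\leq CS^{-2}$, and so $|-4\pi a_jK(2d_j)-e_j|\leq CS^{-2}$. It follows that $|\dot q_j-e_j|\leq CS^{-2}+f$, and we integrate once more.
\end{proof}

Divide $[0,T_0]$ into the intervals $J_j=[(j-\frac12)S,(j+\frac12)S]$, where $J_1$ is extended to $0$ and $J_N$ is extended to $T_0$.

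\begin{prop}\label{field}
Suppose that \eqref{A} holds on $I$. Let $\omega_\nu(t)$ be a continuous family of functions of one sign, with integral $\Gamma_\nu$ and with support within distance $2\sigma$ of $z_\nu(t)$. Put $b=\sum_\nu K*\omega_\nu$, and let $\beta_t$ be the flow of $\tilde b$ from time $0$. Then
\[
\int_{I\cap[-T,0]}\norm{\tilde b}_{k+2}\,dt\leq\frac CS,\qquad \int_{I\cap[0,T_0]}\norm{\tilde b}_{k+2}\,dt\leq C,
\]
and for $t\in I\cap J_j$ we have
\[
\norm{\beta_t-F_j^{\,t-jS}\circ\Psi_{j-1}}_{k+1}\leq CS^{-1/2}.
\]
\end{prop}

\begin{proof}
By \eqref{distance}, the field $b$ differs from $\sum_j4\pi a_jV(\cdot\,;q_j,d_j)$ by at most $C\sigma$ in $C^{k+2}(\overline B_{R+1})$. The $j$-th term of the sum has norm at most $C(1+|t-jS|)^{-2}$ there. Since $\sigma T=S^{-4}$, the two integral bounds follow.

For $0\leq t\leq T_0$, condition \eqref{A} says that $(q_j,d_j)$ is within $CS^{-1/2}$ of $(q_j^*,a_je_j^\perp)$. Hence
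\[
\Big\|\tilde b(t)-\sum_j\tilde w_j(t-jS)\Big\|_{k+2}\leq CS^{-1/2}\sum_j(1+|t-jS|)^{-2}+C\sigma .
\]
Let $b^*(t)=\tilde w_j(t-jS)$ for $t\in J_j$. The integral of $\norm{\tilde w_j(t-jS)}_{k+2}$ over the complement of $J_j$ is at most $C/S$. So the integral of $\norm{\tilde b-b^*}_{k+2}$ over $I\cap[0,T_0]$ is at most $CS^{-1/2}$. By Lemma \ref{gronwall}, $\beta_t$ is within $CS^{-1/2}$ of the flow of $b^*$ in $C^{k+1}$.

By the same lemma, the flow of $b^*$ across $J_i$ is within $C/S$ of $F_i^\infty$. Its flow from the beginning of $J_j$ to $t$ is within $C/S$ of $F_j^{\,t-jS}$. All these maps are at bounded $C^{k+2}$-distance from the identity, so we may compose the at most $N$ estimates.
\end{proof}

\section{Concentrated smooth vortices}\label{s:blobs}

The following lemma is a form of the localisation theorem of Marchioro and Pulvirenti \cite{MaPu}. We need it with uniform constants, so we include a proof. It uses higher moments, in the manner of \cite{ISG}. Fix a smooth radial function $g\geq0$ with support in the unit disc and with $\int g=1$.

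\begin{lemma}\label{localisation}
Given $\Gamma\neq0$ and $L,T,\sigma>0$, the following holds for all sufficiently small $\kappa>0$. Let $I\subset[-T,T]$ be an interval containing $0$. Let $\varpi(t)$, $t\in I$, be obtained by transporting
\[
\varpi(0)=\Gamma\kappa^{-2}g((x-z_0)/\kappa)
\]
along an area-preserving flow with velocity $K*\varpi+E$. Suppose that $E(t,\cdot)$ is $L$-Lipschitz on $\supp\varpi(t)$. Then the centre $z=\Gamma^{-1}\int x\,\varpi\,dx$ satisfies
\[
\dot z=\Gamma^{-1}\int E\,\varpi\,dx,
\]
and $\supp\varpi(t)$ lies within distance $\sigma$ of $z(t)$.
\end{lemma}

\begin{proof}
The formula for $\dot z$ holds because $K$ is odd. In the rest of the proof, constants depend only on $g,\Gamma,L,T,\sigma$. Put $\xi=x-z(t)$, let $\mu$ be the probability measure $\Gamma^{-1}\varpi\,dx$, and let $m_p=\int|\xi|^p\,d\mu$. On the support of $\mu$ we have
\begin{equation}\label{external}
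|E-\dot z|\leq L(|\xi|+m_1).
\end{equation}
For $p\geq2$, the contribution of $E-\dot z$ to $\dot m_p$ is thus at most $pL(m_p+m_{p-1}m_1)\leq2pLm_p$ in absolute value. After symmetrisation, the contribution of $K*\varpi$ is
\[
-\frac{p\Gamma}{4\pi}\iint\big(|\xi|^{p-2}-|\xi'|^{p-2}\big)\frac{\xi\cdot\xi'^\perp}{|\xi-\xi'|^2}\,d\mu\,d\mu' .
\]
This vanishes for $p=2$, so $m_1\leq m_2^{1/2}\leq C\kappa$. For $p\geq3$ we use
\[
|\xi\cdot\xi'^\perp|\leq|\xi-\xi'|\min(|\xi|,|\xi'|),\qquad
\big||\xi|^{p-2}-|\xi'|^{p-2}\big|\leq p\,|\xi-\xi'|\max(|\xi|,|\xi'|)^{p-3}.
\]
This gives $|\dot m_p|\leq C_p(m_{p-3}m_1+m_p)$. Since $m_0=1$ and $m_p(0)\leq\kappa^p$, we obtain successively $m_3\leq C\kappa$, $m_6\leq C\kappa^2$ and $m_9\leq C\kappa^3$.

Put $\sigma_1=\frac12\sigma e^{-LT}$, and consider a particle of the support at a time when $|\xi|\geq\sigma_1$. For $|\xi'|\leq\sigma_1/2$, the radial component of $K(\xi-\xi')$ is at most
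\[
\frac{|\xi'|}{2\pi|\xi-\xi'|^2}\leq C|\xi'|.
\]
So this part of the vorticity contributes at most $Cm_1\leq C\kappa$ to the radial velocity. The remaining part has $L^1$-norm at most $Cm_9\leq C\kappa^3$ and $L^\infty$-norm at most $C\kappa^{-2}$. By the inequality $\norm{K*f}_{L^\infty}\leq C(\norm f_{L^1}\norm f_{L^\infty})^{1/2}$, it contributes at most $C\kappa^{1/2}$.

Together with \eqref{external}, this gives $\big|\frac d{dt}|\xi|\big|\leq L|\xi|+C\kappa^{1/2}$ whenever $|\xi|\geq\sigma_1$. For small $\kappa$ we conclude that $|\xi|\leq(\sigma_1+C\kappa^{1/2}T)e^{LT}<\sigma$ throughout $I$.
\end{proof}

\section{The Biot--Savart law in Lagrangian coordinates}\label{s:BS}

For an area-preserving diffeomorphism $\eta$ and a compactly supported function $\zeta$, put
\[
U(\eta,\zeta)=\big(K*(\zeta\circ\eta^{-1})\big)\circ\eta .
\]
That this expression loses no derivatives is the observation underlying \cite{EM}. We need the following estimate.

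\begin{lemma}\label{BS}
Let $k\geq2$. Suppose that $\supp\zeta\subset\overline B_\rho$ and $\norm{\eta-\id}_{k,\alpha}\leq A$. Then
\[
\norm{U(\eta,\zeta)}_{k,\alpha}\leq C\norm{\zeta}_{k-1,\alpha},\qquad
\norm{U(\eta,\zeta)-K*\zeta}_{k,\alpha}\leq C\norm{\eta-\id}_{k,\alpha}\norm{\zeta}_{k-1,\alpha},
\]
where $C$ depends only on $k,\alpha,\rho,A$.
\end{lemma}

\begin{proof}
Since $\det D\eta=1$, the matrix $(D\eta)^{-1}$ is the adjugate $\adj D\eta$, which is linear in $D\eta$. It follows that $\norm{\eta^{-1}-\id}_{k,\alpha}\leq C$. The function $\zeta\circ\eta^{-1}$ is supported in a fixed disc. So \eqref{composition} and the Schauder estimate for the Newtonian potential show that $u=K*(\zeta\circ\eta^{-1})$ and $U=u\circ\eta$ have $C^{k,\alpha}$-norm at most $C\norm\zeta_{k-1,\alpha}$.

Put $W=U-K*\zeta$ and $\Lambda=\norm{\eta-\id}_{k,\alpha}\norm\zeta_{k-1,\alpha}$. We have
\[
DU-(Du)\circ\eta=DU\,(\mathbf 1-\adj D\eta).
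\]
Moreover $\Div u=0$ and $(\curl u)\circ\eta=\zeta$. Hence $\Div W$ and $\curl W$ have $C^{k-1,\alpha}$-norm at most $C\Lambda$.

Next,
\[
W(x)=\int\big(K(\eta(x)-\eta(y))-K(x-y)\big)\zeta(y)\,dy .
\]
By the identity $2\pi|K(s)-K(s')|=|s-s'|/(|s||s'|)$, the kernel is at most $C\norm{\eta-\id}_1/|x-y|$. Thus $\norm W_0\leq C\Lambda$. Now apply the interior Schauder estimate \cite[Chapters 4 and 6]{GT} on all unit discs to the equation $\Delta W=\nabla\Div W+\nabla^\perp\curl W$.
\end{proof}

\section{Isotopies approximated by Euler flows, main technical result}\label{s:technical}

\begin{theorem}\label{technical}
Let $D=\overline B_\rho$ and $k\geq2$. There are constants $r_0,C_0>0$, depending only on $\rho,k,\alpha$, with the following property.

For every isotopy $(\psi^s)$ and every $\eps>0$, there are $T,T_0>0$ and a function $\omega^c\in C_c^\infty(\R^2\setminus D)$ of integral zero such that the following holds. Let $v$ be any divergence-free field with support in $D$ and with $\norm v_{k,\alpha}\leq r_0$. Then the flow of the solution of \eqref{euler} with
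\[
\omega(0)=\omega^c+T^{-1}\curl v
\]
satisfies
\begin{enumerate}
\item $\norm{\Phi_{sT_0}-\psi^s}_{k,\alpha;D}\leq\eps$ for all $s\in[0,1]$;
\item $\norm{\Phi_{-T}-\id+v}_{k,\alpha;D}\leq C_0\norm v_{k,\alpha}^2+\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $\eps<1$. Choose $R$ with $\psi^s(D)\subset B_{R-2}$ for all $s$. Apply Theorem \ref{schedule} with $m=k+1$, and with $\delta$ so small that the errors there are at most $\eps/2$ in $C^{k,\alpha}(D)$. We use the notation of Section \ref{s:nested} for the resulting passages. We will take $S$ large, and then a radius $\kappa<\sigma$ small. Constants $C$ are independent of $S$, $\kappa$ and $v$. The constants $C_1,C_2$ depend only on $\rho,k,\alpha$.

Define $T,T_0,\sigma$ by \eqref{scales}. Let $\omega^c=\sum_\nu\omega_\nu(0)$, where
\[
\omega_{j,\pm}(0)=\Gamma_{j,\pm}\,\kappa^{-2}g\big((x-q_j^*(0)\mp a_je_j^\perp)/\kappa\big).
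\]
Put $\zeta=T^{-1}\curl v$, so that $K*\zeta=v/T$. The solution decomposes as $\omega=\omega^{\inn}+\sum\omega_\nu$, where $\omega^{\inn}(t)=\zeta\circ\Phi_t^{-1}$ and $\omega_\nu(t)=\omega_\nu(0)\circ\Phi_t^{-1}$. Let $z_\nu(t)$ be the centre of $\omega_\nu(t)$. Put $b=\sum K*\omega_\nu$ and $u^{\inn}=K*\omega^{\inn}$.

Let $I$ be the maximal interval in $[-T,T_0]$ that contains $0$ and on which \eqref{A} holds, together with
\begin{gather}
\supp\omega_\nu(t)\text{ lies within distance $2\sigma$ of $z_\nu(t)$ for all $\nu$},\label{B}\tag{B}\\
\Phi_t(D)\subset\overline B_R .\label{C}\tag{C}
\end{gather}
These are closed conditions. We will show that on $I$ each of them holds with room to spare. Then $I=[-T,T_0]$ by continuity.

For $t\in I$, let $\eta_t$ be the flow of $\tilde b+u^{\inn}$. By \eqref{C} it agrees with $\Phi_t$ on $D$. Hence $\omega^{\inn}=\zeta\circ\eta_t^{-1}$, and
\begin{equation}\label{eta}
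\partial_t\eta_t=\tilde b(t)\circ\eta_t+U(\eta_t,\zeta).
\end{equation}
By Theorem \ref{classical}, the map $t\mapsto\eta_t-\id$ is continuous with values in $C^{k,\alpha}$. Proposition \ref{field} applies on $I$.

\smallskip
\emph{First step: negative times.} As long as $\norm{\eta_t-\id}_{k,\alpha}\leq1$, we can integrate \eqref{eta} using \eqref{composition}, Proposition \ref{field} and Lemma \ref{BS}. Since $|t|\leq T$, this gives
\begin{equation}\label{slow}
\norm{\eta_t-\id}_{k,\alpha}\leq C/S+C_1\norm v_{k,\alpha}.
\end{equation}
Put $r_0=1/(4C_1)$. For large $S$ the right-hand side is at most $\frac12$, so \eqref{slow} holds for all negative $t\in I$. The second estimate of Lemma \ref{BS} then yields
\begin{equation}\label{slow2}
\Big\|\eta_t-\id-\frac tT\,v\Big\|_{k,\alpha}\leq C/S+C_2\norm v_{k,\alpha}\big(C/S+C_1\norm v_{k,\alpha}\big).
\end{equation}

\emph{Second step: positive times.} By Proposition \ref{field} and Lemma \ref{gronwall}, the flow $\beta_t$ of $\tilde b$ satisfies $\norm{\beta_t-\id}_{k+1}\leq C$. Put $y(t)=\norm{\eta_t-\beta_t}_{k,\alpha}$. As long as $y\leq1$, equation \eqref{eta}, together with \eqref{composition} and Lemma \ref{BS}, gives
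\[
y(t)\leq C\int_0^t\norm{\tilde b}_{k+2}\,y\,dt'+CT_0/T .
\]
Hence $y\leq CS^{-3}$ for all positive $t\in I$. For $t\in J_j$ we have $|\frac t{T_0}-\frac j{N+1}|\leq\frac1{N+1}$. So Proposition \ref{field} and the choice of the passages give
\begin{equation}\label{fast}
\norm{\Phi_t-\psi^{t/T_0}}_{k,\alpha;D}\leq\eps/2+CS^{-1/2}.
\end{equation}
For large $S$, \eqref{slow} and \eqref{fast} show that $\Phi_t(D)\subset B_{R-1}$ on $I$. This improves \eqref{C}.

\smallskip
\emph{Third step: the vortices.} The function $\omega_\nu$ is transported by $K*\omega_\nu+E_\nu$, where $E_\nu$ is generated by the rest of the vorticity. By \eqref{A}, \eqref{B} and \eqref{C}, that vorticity is at distance at least $c$ from the disc of radius $2\sigma$ about $z_\nu$. Its $L^1$-norm is at most $C$. So $E_\nu$ is $C$-Lipschitz on this disc. For $\kappa$ small, depending on $S$ but not on $v$ or $I$, Lemma \ref{localisation} improves $2\sigma$ to $\sigma$ in \eqref{B}.

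The formula for the centre in that lemma shows that the $z_\nu$ solve the system of Proposition \ref{ode}, with $|f_\nu|\leq|u^{\inn}(t,z_\nu)|+C\sigma$. We have $\norm{\omega^{\inn}}_{L^1}\leq C/T$, so \eqref{distance} gives
\[
|u^{\inn}(t,z_{j,\pm})|\leq\frac C{T(1+|t-jS|)} .
\]
Therefore $\int_I|f_\nu|\,dt\leq CT^{-1}\log T\leq S^{-2}$, and Proposition \ref{ode} improves \eqref{A}.

\smallskip
Thus $I=[-T,T_0]$. For large $S$, statement (1) follows from \eqref{fast}. Statement (2) follows from \eqref{slow2} at $t=-T$, with $C_0=C_1C_2$.
\end{proof}

\begin{theorem}\label{isotopy}
Let $(\psi^t)$ be an isotopy, let $Q$ be compact, and let $k\geq2$ and $\eps>0$. There is $\omega_0\in C_c^\infty(\R^2)$ of integral zero, vanishing near $Q$, whose flow satisfies $\norm{\Phi_t-\psi^t}_{k;Q}\leq\eps$ for all $t\in[0,1]$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{technical} with $D\supset Q$ and $v=0$, and take $\omega_0=T_0\,\omega^c$.
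\end{proof}

\section{The main theorem}\label{s:main}

Every smooth area-preserving diffeomorphism $\varphi$ of $\R^2$ is the end of an isotopy. Indeed, choose a smooth path $A_t$ in $\mathrm{SL}(2,\R)$ from $D\varphi(0)^{-1}$ to the identity, and put
\begin{equation}\label{alexander}
\psi^t(x)=t\varphi(0)+A_t\,\frac{\varphi(tx)-\varphi(0)}t .
\end{equation}
This extends smoothly to $t=0$, with $\psi^0=\id$ and $\psi^1=\varphi$.

\begin{theorem}\label{main}
Let $\varphi$ be a smooth area-preserving diffeomorphism of $\R^2$, let $Q$ be compact, and let $n\geq1$. There is $\omega_0\in C_c^n(\R^2)$ with $\int\omega_0=0$ whose flow satisfies $\Phi_1=\varphi$ on $Q$.
\end{theorem}

\begin{proof}
Put $k=n+1$, and choose $\rho$ with $Q\subset B_{\rho-2}$. Let $D=\overline B_\rho$ and $D_0=\overline B_{\rho-1}$.

\smallskip
\emph{A projection.} For a vector field $W\in C^{1,\alpha}(D_0)$, let $q$ and $H$ be determined by
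\[
\Delta q=\Div W,\qquad q|_{\partial D_0}=0,\qquad W-\nabla q=\nabla^\perp H,\qquad H(0)=0 .
\]
Fix a linear extension operator $\mathcal E$, from functions on $D_0$ to functions supported in $D$, which is bounded on both $C^{2,\alpha}$ and $C^{k+1,\alpha}$. A reflection of sufficiently high order, followed by a cut-off, will do. Define
\[
PW=\nabla^\perp(\mathcal EH).
\]
This is a divergence-free field supported in $D$. By the Schauder estimates for the Dirichlet problem \cite[Chapter 6]{GT}, $P$ is bounded on $C^{1,\alpha}$ and on $C^{k,\alpha}$. Let $\norm P$ be its norm on the latter space. By construction:
\begin{itemize}
\item[(a)] if $v$ is in the image of $P$, then $P(v|_{D_0})=v$;
\item[(b)] if $PW=0$, then $W=\nabla q$ for a function $q\in C^{2,\alpha}(D_0)$ vanishing on $\partial D_0$.
\end{itemize}

\emph{The fixed point.} Let $r_0,C_0$ be given by Theorem \ref{technical}. Fix $r\leq r_0$ with $C_0\norm Pr\leq\frac12$ and $r+C_0r^2\leq\frac18$. Let $\mathcal C$ be the set of divergence-free fields $v$ supported in $D$ with $\norm v_{k,\alpha}\leq r$. It is a convex compact subset of $C^{1,\alpha}$.

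Apply Theorem \ref{technical} to the isotopy \eqref{alexander}, with a number $\eps\leq1$ to be chosen. For $v\in\mathcal C$, let $\Phi^v_t$ be the resulting flow. On $D_0$ we put
\[
G^v=\varphi^{-1}\circ\Phi^v_{T_0},\qquad W^v=\Phi^v_{-T}-G^v .
\]
By statement (1) of that theorem and \eqref{composition}, we have $\norm{G^v-\id}_{k,\alpha;D_0}\leq C_\varphi\eps$. Here $C_\varphi$ depends only on $\varphi,\rho,k,\alpha$. By statement (2), the map
\[
\mathcal F(v)=P\big(v|_{D_0}+W^v\big)
\]
satisfies
\[
\norm{\mathcal F(v)}_{k,\alpha}\leq\norm P\big(C_0r^2+(1+C_\varphi)\eps\big).
\]
Choose $\eps$ so that $\norm P(1+C_\varphi)\eps\leq r/2$ and $(1+C_\varphi)\eps\leq\frac18$. Then $\mathcal F$ maps $\mathcal C$ into itself.

The maps $\Phi^v_{-T}$ and $\Phi^v_{T_0}$ depend continuously on $v\in\mathcal C$ in $C^0(D_0)$, by the remark after Theorem \ref{classical}. They are bounded in $C^{k,\alpha}(D_0)$ with $k\geq2$, so they also depend continuously on $v$ in $C^{1,\alpha}(D_0)$. Thus $\mathcal F$ is continuous, and it has a fixed point $v$ by Schauder's theorem. By (a) we have $PW^v=0$. By (b), and dropping $v$ from the notation,
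\[
\Phi_{-T}=G+\nabla q\quad\text{on }D_0,\qquad q|_{\partial D_0}=0 .
\]

\emph{Incompressibility removes the gradient.} Both $\Phi_{-T}$ and $G$ have Jacobian $1$. For $2\times2$ matrices one has $\det(A+B)-\det A=\tr(\adj(A+\frac12B)B)$. Hence
\[
\tr\big(\mathcal A\,D^2q\big)=0,\qquad\text{where}\quad\mathcal A=\tfrac12\adj(DG+D\Phi_{-T}).
\]
By our choice of $r$ and $\eps$, the entries of $\mathcal A-\mathbf 1$ are at most $\frac14$ in absolute value. So this is a uniformly elliptic linear equation for $q$, without terms of lower order. The maximum principle \cite[Theorem 3.1]{GT} gives $q=0$.

We have shown that $\varphi\circ\Phi_{-T}=\Phi_{T_0}$ on $D_0$. In other words,
\[
\Phi_{T_0}\circ\Phi_{-T}^{-1}=\varphi\qquad\text{on }\Phi_{-T}(D_0).
\]
The map $\Phi_{-T}$ moves the points of $D_0$ by less than $1$. By a degree argument, $\Phi_{-T}(D_0)$ therefore contains $B_{\rho-2}$, and hence $Q$.

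Finally, $\Phi_{T_0}\circ\Phi_{-T}^{-1}$ is the flow of our solution from time $-T$ to time $T_0$. So $\omega_0=(T+T_0)\,\omega(-T)$ has the required time-one map. It is compactly supported, of class $C^{n,\alpha}$, and of integral zero.
\end{proof}

\section{Prescribed initial motion, and viscous fluids}\label{s:appl}

The vorticity is carried along by the flow, so a given vorticity can only evolve into its own rearrangements. The next statement shows that it can be brought close to any smooth rearrangement by adding distant vortices.

\begin{corollary}
Let $u^*$ be a smooth, compactly supported, divergence-free field. Let $\varphi$ be a smooth area-preserving diffeomorphism of $\R^2$, let $D$ be a closed disc about the origin containing $\supp u^*$, and let $k\geq2$ and $\eps>0$. There are $\tau>0$ and $\omega^1\in C_c^\infty(\R^2\setminus D)$ such that the solution with initial vorticity $\curl u^*+\omega^1$ satisfies $\norm{\Phi_\tau-\varphi}_{k;D}\leq\eps$.
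\end{corollary}

\begin{proof}
Apply Theorem \ref{technical} to the isotopy \eqref{alexander} and to $v=cu^*$, with $c>0$ small. Rescale the solution by $\lambda=T/c$, and take $\omega^1=\lambda\omega^c$ and $\tau=T_0/\lambda$.
\end{proof}

The approximation also survives viscosity, provided that it is carried out quickly.

\begin{corollary}
Fix a viscosity $\nu>0$, and let $(\psi^t),Q,k,\eps$ be as in Theorem \ref{isotopy}. For every sufficiently small $\tau>0$ there is a smooth finite-energy solution of the unforced Navier--Stokes equation on $\R^2$ whose flow satisfies $\norm{\Phi_{\tau t}-\psi^t}_{k;Q}\leq\eps$ for all $t\in[0,1]$.
\end{corollary}

\begin{proof}
Let $u$ be the solution given by Theorem \ref{isotopy} for $\eps/2$. Its vorticity has integral zero, so $u(0)$ lies in every Sobolev space $H^m$. Let $u^\mu$ be the Navier--Stokes solution with viscosity $\mu$ and the same initial velocity. As $\mu\to0$, it converges to $u$ in every $H^m$, uniformly on $[0,1]$, see \cite[Chapter 3]{MB}. By Lemma \ref{gronwall}, the flows converge in $C^k$. The field $\tau^{-1}u^{\nu\tau}(t/\tau,x)$ solves the Navier--Stokes equation with viscosity $\nu$, and for small $\tau$ it has the required property.
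\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} E.~Anders\'en and L.~Lempert, \emph{On the group of holomorphic automorphisms of $\mathbb C^n$}, Invent. Math. \textbf{110} (1992), 371--388.

\bibitem{Arnold} V.~I.~Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier \textbf{16} (1966), 319--361.

\bibitem{BT} P.~Berger and D.~Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. \textbf{349} (2019), 1234--1288.

\bibitem{Brenier} Y.~Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. \textbf{2} (1989), 225--255.

\bibitem{Coron} J.-M.~Coron, \emph{On the controllability of 2-D incompressible perfect fluids}, J. Math. Pures Appl. \textbf{75} (1996), 155--188.

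\bibitem{Darwin} C.~Darwin, \emph{Note on hydrodynamics}, Proc. Cambridge Philos. Soc. \textbf{49} (1953), 342--354.

\bibitem{EM} D.~G.~Ebin and J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.

\bibitem{EMP} D.~G.~Ebin, G.~Misio\l ek and S.~C.~Preston, \emph{Singularities of the exponential map on the volume-preserving diffeomorphism group}, Geom. Funct. Anal. \textbf{16} (2006), 850--868.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GH} O.~Glass and T.~Horsin, \emph{Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches}, J. Math. Pures Appl. \textbf{93} (2010), 61--90.

\bibitem{ISG} D.~Iftimie, T.~C.~Sideris and P.~Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations \textbf{24} (1999), 1709--1730.

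\bibitem{KMS} B.~Khesin, G.~Misio\l ek and A.~Shnirelman, \emph{Geometric hydrodynamics in open problems}, Arch. Ration. Mech. Anal. \textbf{247} (2023), article 15.

\bibitem{MB} A.~J.~Majda and A.~L.~Bertozzi, \emph{Vorticity and incompressible flow}, Cambridge University Press, 2002.

\bibitem{MaPu} C.~Marchioro and M.~Pulvirenti, \emph{Vortices and localization in Euler flows}, Comm. Math. Phys. \textbf{154} (1993), 49--61.

\bibitem{Maxwell} J.~C.~Maxwell, \emph{On the displacement in a case of fluid motion}, Proc. London Math. Soc. \textbf{3} (1869), 82--87.

\bibitem{MP} G.~Misio\l ek and S.~C.~Preston, \emph{Fredholm properties of Riemannian exponential maps on diffeomorphism groups}, Invent. Math. \textbf{179} (2010), 191--227.

\bibitem{Nersesyan} V.~Nersesyan, \emph{Approximate controllability of Lagrangian trajectories of the 3D Navier--Stokes system by a finite-dimensional force}, Nonlinearity \textbf{28} (2015), 825--848.

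\bibitem{Sh85} A.~I.~Shnirelman, \emph{The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid}, Mat. Sb. \textbf{128} (1985), 82--109.

\bibitem{Sh94} A.~I.~Shnirelman, \emph{Generalized fluid flows, their approximation and applications}, Geom. Funct. Anal. \textbf{4} (1994), 586--620.

\bibitem{Sh05} A.~I.~Shnirelman, \emph{Microglobal analysis of the Euler equations}, J. Math. Fluid Mech. \textbf{7} (2005), S387--S396.

\bibitem{SZ} S.~Sivek and R.~Zentner, \emph{$SU(2)$-cyclic surgeries and the pillowcase}, J. Differential Geom. \textbf{121} (2022), 101--185.

\bibitem{Turaev} D.~Turaev, \emph{Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps}, Nonlinearity \textbf{16} (2003), 123--135.

\bibitem{Zentner} R.~Zentner, \emph{Integer homology 3-spheres admit irreducible representations in $\mathrm{SL}(2,\mathbb C)$}, Duke Math. J. \textbf{167} (2018), 1643--1712; arXiv:1605.08530.

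\end{thebibliography}

\end{document}
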